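\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Superfluidity of a Fermi Gas at a Narrow Feshbach Resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

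\begin{abstract}
We consider the two-channel model of spin-$\frac12$ fermions near a Feshbach resonance, in three-dimensional continuous space and with a coupling of finite range. We prove that, if the resonance is narrow enough, the ground state has off-diagonal long-range order in the thermodynamic limit. This holds on the BCS side, on the molecular side and at the resonance itself. As the width tends to zero, the molecules condense completely and the correlation functions of the atoms approach those of the BCS state, uniformly in the volume and in the distances.
\end{abstract}

\maketitle

\section{Introduction}

A Feshbach resonance allows one to move the scattering length of a cold gas through infinity by changing a magnetic field. In a gas of fermions with two spin states, this is expected to turn a Bose-Einstein condensate of molecules continuously into a BCS superfluid of Cooper pairs \cite{Le}. The two-body mechanism was analysed by Carlone, Correggi, Finco and Teta \cite{CCFT}, who locate the poles of the effective scattering length for two coupled channels and name this crossover among their motivations. Here we take up the many-body question of whether the gas is in fact a superfluid. We use the criterion of off-diagonal long-range order \cite{Y}: in an infinite system, the correlation between a pair removed at one point and a pair inserted at another must not decay with the distance.

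The standard many-body description \cite{FL,HKCW,TFMK} retains one bound state of the closed channel. It is represented by a Bose field $b$, coupled to the Fermi fields $\psi_\up,\psi_\dn$ of the open channel:
\begin{equation}\label{H}
H=\sum_{\sigma}\int\psi_\sigma^*(-\nabla^2-\mu)\psi_\sigma+\int b^*\big(-\tfrac12\nabla^2+\lambda-2\mu\big)b-g\int\big(b^*\Pi+\Pi^*b\big).
\end{equation}
Here $\mu$ is the chemical potential and $\lambda$ is the detuning, which is controlled by the magnetic field. The operator
\[
\Pi(x)=\psi_\dn(w_x)\psi_\up(w_x),\qquad w_x=w(\cdot-x),
\]
removes two atoms near $x$. For two atoms with total momentum zero the model is solvable, and its scattering length is
\begin{equation}\label{a}
a(\lambda)=-\frac{g^2\hat w(0)^4}{8\pi(\lambda-\lambda_0)},\qquad\lambda_0=g^2\int\frac{\dd k}{(2\pi)^3}\frac{\hat w(k)^4}{2k^2}.
\end{equation}
Thus $g^2$ measures the width of the resonance, and a bound state exists only for $\lambda<\lambda_0$.

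The heuristic treatment of \eqref{H} replaces $g\,b(x)$ by a constant $\Delta e^{i\vartheta}$. The atoms then have a quadratic Hamiltonian, whose ground state is the BCS state, and minimization over $\Delta$ gives the gap equation. Andreev, Gurarie and Radzihovsky \cite{AGR,GR} argued that this becomes exact for a narrow resonance. The substitution, however, presupposes that the phase $\vartheta$ is the same throughout the sample. Twisting the phase over a length $R$ costs an energy per volume of order $(gR)^{-2}$. At fixed $g$, estimates of the energy density therefore cannot justify it as $R\to\infty$.

\medskip

Rigorous work on BCS theory mostly concerns the reduced Hamiltonian, whose interaction has infinite range \cite{Bo,Ha}, or the BCS functional, where the restriction to quasi-free states is assumed \cite{HS}. For short-range Hamiltonians, long-range order of pairs has been shown in special lattice models, such as solvable ones \cite{EKS} and half-filled ones which are reflection positive in space \cite{K}. We know of no earlier proof for a continuum model of finite range with a Fermi surface. Even for bosons, condensation in the thermodynamic limit was obtained only very recently \cite{O1,O2}, for dilute gases with repulsive pair potentials. Those results do not apply to \eqref{H}, where the molecules interact only through the fermions. We do not use them, and we claim no priority over them for the purely probabilistic part of our argument.

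\medskip

In this paper we prove long-range order for \eqref{H} at fixed small $g$, in arbitrarily large volume, and we show that the ground state approaches the BCS state at all distances as $g\to0$.

The argument has three parts. First, Lieb's spin reflection positivity \cite{Li} gives a probability measure on the imaginary-time histories of the molecules. The fermions affect this measure only through the points where molecules are created or destroyed, and in between a molecule is a free Brownian bridge. This bounds the condensate from below by a quantity which involves only independent Gaussian points with random centres. Second, local energy estimates show that regions with few centres are exponentially rare. Third, we show that one can hardly tell where a point has been removed from such a Gaussian cloud. The idea of hiding a missing point by shifting its neighbours along a random path comes from Peres and Sly \cite{PS}, and it rests on the unpredictable paths of Benjamini, Pemantle and Peres \cite{BPP}. Such paths were used to prove long-range order for classical disordered spins in \cite{GS}. We prove the versions that we need.

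\medskip

Section \ref{sec:main} contains the assumptions and the results. In Section \ref{sec:classical} we discuss the solvable model with a classical pairing field and deduce the ground state energy. Section \ref{sec:lemmas} collects notation and technical lemmas. The local density of molecules is studied in Section \ref{sec:density}, and long-range order is proved in Section \ref{sec:order}.

\section{Main Results}\label{sec:main}

We work on the torus $\Lambda=\R^3/L\Z^3$. Sums over momenta run over $(2\pi/L)\Z^3$, and $\int_k$ stands for $(2\pi)^{-3}\int_{\R^3}\dd k$. We set $\hat w(k)=\int e^{-ik\cdot x}w(x)\dd x$ and $b_q=L^{-3/2}\int e^{-iq\cdot x}b(x)\dd x$, and we define $\Pi_q$ in the same way. We write
\[
N_b(f)=\int f\,b^*b,\qquad N_a(f)=\sum_\sigma\int f\,\psi_\sigma^*\psi_\sigma,\qquad\TT=\tfrac12\int\nabla b^*\cdot\nabla b .
\]
A set in place of $f$ stands for its indicator function, and $N_b=N_b(\Lambda)$, $N_a=N_a(\Lambda)$.

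\begin{assumption}\label{A1}
The form factor $w\in C_c^\infty(\R^3)$ is real and radial, and $\hat w>0$.
\end{assumption}

For $s\geq0$ let
\[
\xi(k)=k^2-\mu,\qquad E_s(k)=\sqrt{\xi(k)^2+s^2\hat w(k)^4}.
\]
It is convenient to use the gap $\Delta$ as a parameter in place of $\lambda$.

\begin{assumption}\label{A2}
The pair $(\mu,\Delta)$ lies in a fixed compact set $\mathscr K\subset\R\times(0,\infty)$, and $\lambda$ is related to it by the gap equation
\begin{equation}\label{gap}
\frac{\lambda-2\mu}{g^2}=\kappa:=\int_k\frac{\hat w^4}{2E_\Delta}.
\end{equation}
\end{assumption}

Both assumptions are in force throughout. Unless stated otherwise, positive constants $C,c$ depend only on $w$ and $\mathscr K$. We denote by $o(1)$ a quantity which tends to zero as $g\to0$, \emph{uniformly} in $(\mu,\Delta)\in\mathscr K$ and in $L\geq g^{-2}$. We put
\[
\rho=\Delta^2/g^2 .
\]

The Hamiltonian \eqref{H} acts on the tensor product of the fermionic Fock space over $L^2(\Lambda;\mathbb C^2)$ and the bosonic Fock space over $L^2(\Lambda)$. Since $\|\Pi(x)\|\leq\|w\|_2^2$, the coupling is bounded relative to $(N_b+1)^{1/2}$. As $\kappa>0$, it follows that $H$ is self-adjoint and bounded below, with compact resolvent. It commutes with translations and with the total number $N_a+2N_b$. Let $E_0$ be its lowest eigenvalue and $P_0$ the corresponding spectral projection. The state at zero temperature is $\omega_0(A)=\tr(P_0A)/\tr P_0$.

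For a constant or a trigonometric polynomial $\zeta$, define the Hamiltonian of the atoms in the pairing field $\zeta$ by
\[
H_\zeta=\sum_\sigma\int\psi_\sigma^*(-\nabla^2-\mu)\psi_\sigma-\int\big(\bar\zeta\,\Pi+\zeta\,\Pi^*\big).
\]
If $\zeta\neq0$ is constant, $H_\zeta$ has a unique ground state, which is the BCS state $\omega^{\rm BCS}_\zeta$.

\begin{theorem}[Condensation and BCS correlations]\label{main}
\mbox{}\\
Let Assumptions \ref{A1} and \ref{A2} hold. Then, as $g\to0$ and uniformly in $L\geq g^{-2}$:
\begin{enumerate}[(i)]
\item every normalized ground state $\Psi$ of $H$ satisfies
\[
\lan\Psi,N_b\Psi\ran=(1+o(1))\rho L^3,\qquad\lan\Psi,b_0^*b_0\Psi\ran=(1+o(1))\rho L^3;
\]
\item for fixed $u_1,\dots,u_n\in C_c^\infty(\R^3)$ and any monomial $A=\prod_{j=1}^n\psi^\#_{\sigma_j}(u_j(\cdot-x_j))$, where $\psi^\#$ is $\psi$ or $\psi^*$,
\[
\sup_{x_1,\dots,x_n\in\Lambda}\bigg|\omega_0(A)-\int_0^{2\pi}\frac{\dd\vartheta}{2\pi}\,\omega^{\rm BCS}_{\Delta e^{i\vartheta}}(A)\bigg|=o(1).
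\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Off-diagonal long-range order]\label{odlro}
\mbox{}\\
For every $\eps>0$ there is $g_0>0$ such that, for all $0<g\leq g_0$, all $L\geq g^{-2}$ and all $x,y\in\Lambda$,
\[
\Re\omega_0\big(\Pi^*(x)\Pi(y)\big)\geq(1-\eps)\kappa^2\Delta^2,\qquad\Re\omega_0\big(b^*(x)b(y)\big)\geq(1-\eps)\rho .
\]
\end{corollary}

\begin{remark}[Thermodynamic limit]
\mbox{}\\
The threshold $g_0$ does not depend on $L$, so one may let $L\to\infty$ at fixed $g$. Integrating the first bound over $x$ and $y$ shows that the two-body density matrix of the atoms has an eigenvalue of the order of the volume. This is the criterion of \cite{Y}.
\end{remark}

\begin{remark}[Range of detunings]
\mbox{}\\
Given $\Delta>0$ and $\lambda$ in a bounded interval, \eqref{gap} has a solution $\mu=\lambda/2+O(g^2)$. The theorem therefore covers the molecular side $\lambda<0$, the resonance $\lambda=\lambda_0$, where \eqref{a} diverges, and the BCS side $\lambda>0$. In the last case two atoms do not bind, the uncoupled atoms have a Fermi surface, and the ratio $\Delta/\mu$ may be any positive number.
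\end{remark}

\begin{remark}[Scope]
\mbox{}\\
The density of atoms is of order one and that of molecules is of order $g^{-2}$, so most particles are in the closed channel. We do not treat broad resonances, and hence not the unitary gas. Nor do we treat the limit $\Delta\to0$ at fixed $g$, positive temperatures or the excitation spectrum. The product form of $\Pi$, which is a momentum cutoff on each atom, is essential for the positivity used in Section \ref{sec:order}.
\end{remark}

\section{Classical Pairing Field}\label{sec:classical}

In this section we only require $L\geq1/g$, and $o(1)$ is uniform in this larger range. For constant $\zeta$, a Bogoliubov transformation gives
\begin{equation}\label{bog}
H_\zeta=\sum_k\big(\xi(k)-E_{|\zeta|}(k)\big)+\sum_{k,\sigma}E_{|\zeta|}(k)\,\alpha_{k\sigma}^*\alpha_{k\sigma},
\end{equation}
where $\alpha_{k\sigma}$ annihilates a quasi-particle of momentum $k$. Adding the energy of the field, we are led to
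\[
\mathcal E(s)=\kappa s^2+\int_k(\xi-E_s),\qquad e(\kappa)=\min_{s\geq0}\mathcal E(s).
\]
The function $\mathcal E$ is strictly convex in $s^2$ and grows quadratically. By \eqref{gap}, its minimum is at $s=\Delta$ and is non-degenerate. Hence, for small $|\delta|$,
\begin{equation}\label{convex}
\mathcal E(s)\geq e(\kappa)+c(s-\Delta)^2,\qquad e(\kappa+\delta)=e(\kappa)+\delta\Delta^2+O(\delta^2).
\end{equation}
The right side of \eqref{gap} has a strictly negative derivative in $\Delta$. So $H+\delta g^2N_b$, in which $\kappa$ is replaced by $\kappa+\delta$, also satisfies Assumption \ref{A2}, with a slightly larger $\mathscr K$.

\begin{lemma}[Non-constant fields]\label{bdg}
\mbox{}\\
For $\zeta=\sum_q\zeta_qe^{iq\cdot x}$ and $s>0$,
\[
H_\zeta\geq\sum_k\Big(\xi-E_s+\frac{s^2\hat w^4}{2E_s}\Big)-L^3\sum_qm_s(q)|\zeta_q|^2,\qquad m_s(q)=\frac1{L^3}\sum_k\frac{\hat w(k)^2\hat w(k+q)^2}{2E_s(k)} .
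\]
\end{lemma}

\begin{proof}
It suffices to consider states built from momenta in a large ball. Let $D$ be the compression to these momenta of $\hat w(-i\nabla)\,\zeta\,\hat w(-i\nabla)$. The lowest energy of the quadratic Hamiltonian is then $\tr\xi-\frac12\tr|\mathsf H|$, where
\[
\mathsf H=\begin{pmatrix}\xi&-D\\-D^*&-\xi\end{pmatrix}.
\]
Let $E_s$ act on both components. From $\tr(|\mathsf H|-E_s)E_s^{-1}(|\mathsf H|-E_s)\geq0$ we get $2\tr|\mathsf H|\leq\tr(\mathsf H^2E_s^{-1}+E_s)$. The energy is therefore at least
\[
\sum_k\Big(\xi-\frac{\xi^2}{2E_s}-\frac{E_s}2\Big)-\frac14\tr\,(DD^*+D^*D)E_s^{-1}.
\]
We insert $\xi^2=E_s^2-s^2\hat w^4$, compute the trace in momentum space and remove the cutoff.
\end{proof}

\begin{proposition}[Ground state energy]\label{energy}
\mbox{}\\
We have $H-\frac12\TT\geq(e(\kappa)-o(1))L^3$ and $E_0\leq(e(\kappa)+o(1))L^3$. In every ground state,
\begin{equation}\label{means}
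\lan\TT\ran=o(1)L^3,\qquad\lan N_b\ran=(1+o(1))\rho L^3 .
\end{equation}
\end{proposition}

\begin{proof}
For the upper bound we use the product of $\omega_\Delta^{\rm BCS}$ and the coherent state with $b(x)=\Delta/g$. By \eqref{bog}, its energy per volume is a Riemann sum for $\mathcal E(\Delta)$.

In $H-\frac12\TT$, the mode $q$ contributes $\epsilon_qb_q^*b_q-g(b_q^*\Pi_q+\Pi_q^*b_q)$, with $\epsilon_q=q^2/4+g^2\kappa$. For $q^2>g$ this is at least $-4g\,\Pi_q^*\Pi_q$, and $\sum_q\Pi_q^*\Pi_q\leq CL^3$. For the modes with $q^2\leq g$ we use the resolution of the identity by coherent states, as in \cite{LSY}. It replaces $b_q$ by $z_q$ and $b_q^*b_q$ by $|z_q|^2-1$. There are at most $CL^3$ such modes, each with $\epsilon_q\leq Cg$. With $\zeta_q=gz_qL^{-3/2}$ we obtain
\[
H-\tfrac12\TT\geq\inf_\zeta\Big[\inf\operatorname{spec}H_\zeta+L^3\sum_q\Big(\kappa+\frac{q^2}{4g^2}\Big)|\zeta_q|^2\Big]-CgL^3 .
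\]
Apply Lemma \ref{bdg} with $s$ slightly larger than $\Delta$. Then $m_s(0)<\kappa$ for large $L$. Also $m_s(q)\leq m_s(0)+Cq^2$, since $m_s$ is even with bounded second derivatives. For small $g$ the terms containing $\zeta$ are thus non-negative. Letting $g\to0$ and then $s\downarrow\Delta$ gives the lower bound.

The first relation in \eqref{means} follows at once. For the second, apply the lower bound to $H\pm\delta g^2N_b$ and use \eqref{convex}.
\end{proof}

\section{Notation and Technical Lemmas}\label{sec:lemmas}

We regard a vector $\Psi$ as a function of the finite set $X\subset\Lambda$ of positions of the molecules, with values in the fermionic Fock space. The measure $\dd X$ equals $\dd x_1\cdots\dd x_n/n!$ on sets of $n$ points, and $(b(x)\Psi)(X)=\Psi(X\cup x)$. For normalized $\Psi$, the number $N_b(f)=\sum_{x\in X}f(x)$ is a random variable with respect to $\|\Psi(X)\|^2\dd X$.

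The ground states below have bounded total number $N_a+2N_b$, because this number is conserved and the ground state space is finite-dimensional.

We shall use the localization of states in Fock space \cite{Lw}. Given a state $\omega$ and a function $0\leq\theta\leq1$, there is a state $\omega^\theta$ with all particles in the support of $\theta$. Its normal ordered correlation functions are those of $\omega$, with each test function $u$ replaced by $\theta u$.

\begin{lemma}[Correlation bounds]\label{ruelle}
\mbox{}\\
Let $U,S\subset\Lambda$ be measurable, and let $\Psi$ be a normalized ground state of $H'=H-\frac12g^2\kappa N_b(U)-N_a(S)$. Then, for all $k$ and almost everywhere,
\[
\|b(x_1)\cdots b(x_k)\Psi\|^2\leq\bar\rho^{\,k},\qquad\bar\rho:=\frac{4\|w\|_2^4}{g^2\kappa^2}\leq C\rho .
\]
\end{lemma}

\begin{proof}
Let $E'$ be the ground state energy, $\Psi_k=b(x_1)\cdots b(x_k)\Psi$, and $h'=-\frac12\nabla^2+g^2\kappa(1-\frac121_U)$. Commuting $H'$ through the annihilation operators gives the pull-through formula
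\[
(H'-E'+h'_1+\dots+h'_k)\Psi_k=g\sum_{j=1}^k\Pi(x_j)\Psi_{k-1}(x_1,\dots,\widehat{x_j},\dots,x_k).
\]
The kernel of $e^{-th'}$ is positive with integral at most $e^{-tg^2\kappa/2}$, and $e^{-t(H'-E')}$ is a contraction. Integrating the semigroup over $t>0$ gives $\sup\|\Psi_k\|\leq\bar\rho^{1/2}\sup\|\Psi_{k-1}\|$.
\end{proof}

\begin{lemma}[Local particle numbers]\label{apriori}
\mbox{}\\
If $U$ is measurable and $S$ is a union of cubes of side at least one, then
\[
g^2N_b(U)\leq C(H-E_0+|U|),\qquad N_a(S)\leq C(H-E_0+|S|).
\]
\end{lemma}

\begin{proof}
If $\Psi$ is a ground state of $H-A$, then $H-A\geq E_0-\lan\Psi,A\Psi\ran$. For $A=\frac12g^2\kappa N_b(U)$, Lemma \ref{ruelle} bounds the last expectation by $C|U|$.

Now let $A=N_a(S)$, and let $E'$ be the ground state energy of $H'=H-A$. Define $\theta>0$ by letting $\theta^2$ be the convolution of $1_S$ with the periodization of $e^{-\sqrt{1+x^2}}$. Then $\theta\geq c$ on $S$, $|\nabla\theta|\leq\theta$ and $\int\theta^2\leq C|S|$. Let $0\leq\gamma\leq1$ be the one-body density matrix of $\Psi$ for the spin $\sigma$. We commute $H'$ with $\psi_\sigma(y)$ in
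\[
0\leq\int\theta(y)^2\lan\psi_\sigma(y)\Psi,(H'-E')\psi_\sigma(y)\Psi\ran\dd y
\]
and find, by Lemma \ref{ruelle},
\[
\Re\tr\big[\theta^2(\xi-1_S)\gamma\big]\leq g\|w\|_2\int\|\theta^2w_x\|_2\|b(x)\Psi\|\dd x\leq C|S| .
\]
Since $\Re(\theta^2\xi)=\theta\xi\theta-|\nabla\theta|^2$, this gives $\tr[\theta\gamma\theta(\xi-2)]\leq C|S|$. On the other hand, $\gamma\leq1$ implies $\tr[\theta\gamma\theta(\xi-3)]\geq-\tr[\theta^2(\xi-3)_-]\geq-C|S|$. Subtracting, we get $\tr\theta\gamma\theta\leq C|S|$, and hence $\lan\Psi,A\Psi\ran\leq C|S|$.
\end{proof}

The next lemma is a variant with fixed endpoints of the construction in \cite{BPP}. It is the step which requires three dimensions. On $\Z^2$ and $\Z_M^2$, $|\cdot|$ denotes the distance to the origin in the supremum norm.

\begin{lemma}[Random paths]\label{paths}
\mbox{}\\
There are absolute constants $C,\eta_0>0$ with the following property. Let $1\leq n\leq M/2$, $y\in\Z^2$ and $|y|\leq n$. There is a random sequence $v_0=0,v_1,\dots,v_n=y$ in $\Z_M^2$, with $|v_{s+1}-v_s|\leq C$, such that two independent copies satisfy
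\[
\E\prod_{s=0}^{n-1}\big(1+\eta\,e^{-|v_s-v_s'|}\big)\leq1+C\eta\qquad\text{for }0\leq\eta\leq\eta_0 .
\]
\end{lemma}

\begin{proof}
Let $Z_{j,i}$ be independent and uniform in $[0,1]^2$. Let $v_s$ be the integer part, modulo $M$, of
\[
V(s)=\frac sn\,y+\sum_{j\geq0}\sum_{i\in\Z}2^{-j/4}Z_{j,i}\,\big(2^j-|s-2^ji|\big)_+,
\]
where only tents supported in $[0,n]$ are kept. At most two tents of each scale overlap, so $V$ has a bounded Lipschitz constant.

Let $0\leq s'\leq s<n$ and $d=\min(s-s',n-s)$. If $d\geq2$, choose $j$ with $2^{j+1}\leq d<2^{j+2}$ and $i$ with $|s-2^ji|\leq2^{j-1}$. This tent is supported in $(s',n)$, so $Z_{j,i}$ does not affect $v_0,\dots,v_{s'}$. Given all other variables, $V(s)$ is uniform in a square of side between $cd^{3/4}$ and $M$. Integrating over $Z_{j,i}$ therefore bounds $e^{-|v_s-v'_s|}$ by $C(1+d)^{-3/2}$. For $d<2$ this bound is trivial.

For $s_1<\dots<s_k$, we apply it successively to $s_k,\dots,s_1$, with $s_0=0$:
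\[
\E\prod_{l=1}^ke^{-|v_{s_l}-v'_{s_l}|}\leq\prod_{l=1}^kC\big(1+\min(s_l-s_{l-1},n-s_l)\big)^{-3/2}.
\]
The sum of the right side over $s_k,\dots,s_1$ is at most $C^k$. Expanding the product in the statement gives the result.
\end{proof}

\section{Local Density of Molecules}\label{sec:density}

Fix $K\geq20$. We divide $\Lambda$ into $M^3$ cubes of side $\ell=L/M$, where $M=\lfloor gL/K\rfloor$. For small $g$ we have $K/g\leq\ell\leq2K/g$, and $M\to\infty$ as $g\to0$. The position of the grid is arbitrary.

For each cube $Q$, choose a smooth function $\vartheta_Q$ with values in $[0,\pi/2]$ and derivatives of order $j$ bounded by $C_jg^j$. We require it to vanish outside $Q$ and within distance $1/g$ of $\partial Q$, and to equal $\pi/2$ at the points of $Q$ at distance at least $2/g$ from $\partial Q$. For a union $S$ of cubes of the grid, set
\[
\theta_Q=\sin\vartheta_Q,\qquad f_S=\sum_{Q\subset S}\theta_Q^2,\qquad\theta_{\rm out}=\cos\sum_{Q\subset S}\vartheta_Q .
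\]

The error in Proposition \ref{energy} is proportional to the total volume. The point of the next bound is that its error is proportional to $|S|$.

\begin{proposition}[Local energy bound]\label{local}
\mbox{}\\
For every $\eps>0$ there are $K$ and $C_\eps$ such that, for small $g$ and every union $S$ of cubes,
\[
N_b(f_S)\geq(1-\eps)\rho|S|-C_\eps\rho\,(H-E_0).
\]
\end{proposition}

\begin{proof}
Let $\omega$ be a state of finite energy. Averaging over $\psi\mapsto-\psi$, we may assume that it is even. Let $U\subset S$ be the set of points within distance $5/g$ of the boundary of their cube, so that $|U|\leq C|S|/K$. We take $g$ so small that $w$ is supported in the ball of radius $1/(2g)$.

We first split $\omega$ by means of $\theta_{\rm out}^2+\sum_{Q\subset S}\theta_Q^2=1$. The particle numbers split exactly. By the IMS formula, the kinetic energies split up to an error $Cg^2\omega(N_b(U)+N_a(S))$. The coupling term at $x$ splits exactly unless $x\in U$. In $\omega$ and in each localized state it is bounded by $g^2\omega(b^*(x)b(x))+C$. Using Lemma \ref{apriori}, we conclude that
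\begin{equation}\label{cut}
\omega^{\theta_{\rm out}}(H)+\sum_{Q\subset S}\omega^{\theta_Q}(H)\leq\omega(H)+C\omega(H-E_0)+C(K^{-1}+g^2)|S| .
\end{equation}

Next, $\omega^{\theta_Q}$ can be regarded as a state on the torus of side $\ell$, with the same energy. Proposition \ref{energy}, with $\kappa+\delta$ in place of $\kappa$, gives
\begin{equation}\label{inside}
\omega^{\theta_Q}(H)\geq(e(\kappa+\delta)-o(1))\ell^3-\delta g^2\omega(N_b(\theta_Q^2)).
\end{equation}

Finally, we refill the cubes. Take the trial state of Proposition \ref{energy} on the torus of side $\ell$. Localize it with a cutoff which vanishes within distance $3/g$ of $\partial Q$, equals one beyond distance $4/g$, and has gradient at most $Cg$. In the trial state, each term of the energy density is bounded, as are the density of atoms and $g^2$ times that of molecules. The localized state therefore has energy at most $(e(\kappa)+C/K+o(1))\ell^3$. We form the product of $\omega^{\theta_{\rm out}}$ with one such state in each $Q\subset S$. The factors are even and their supports are at least $1/g$ apart, so the energies add:
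\begin{equation}\label{fill}
E_0\leq\omega^{\theta_{\rm out}}(H)+(e(\kappa)+C/K+o(1))|S| .
\end{equation}

Combining \eqref{cut}--\eqref{fill} with \eqref{convex}, we get
\[
\delta g^2\omega(N_b(f_S))\geq\big(\delta\Delta^2-C\delta^2-C/K-o(1)\big)|S|-C\omega(H-E_0).
\]
It remains to choose $\delta>0$ small, then $K$ large, then $g$ small.
\end{proof}

\begin{proposition}[Lower tail]\label{tail}
\mbox{}\\
For every $\eps>0$ there are $K$ and $c_\eps>0$ such that, for small $g$, in every ground state and for every union $S$ of cubes,
\[
\PP\big(N_b(f_S)\leq(1-\eps)\rho|S|\big)\leq e^{-c_\eps\rho|S|}.
\]
\end{proposition}

\begin{proof}
We combine an Agmon estimate with Herbst's argument. Let $f=f_S$ and $0\leq s\leq1$. Denote by $\lan\cdot\ran_s$ the expectation in the normalized vector proportional to $e^{-sN_b(f)}\Psi$. We conjugate the eigenvalue equation by $e^{-sN_b(f)}$ and take the real part of its expectation:
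\[
\lan H-E_0\ran_s=\frac{s^2}2\lan N_b(|\nabla f|^2)\ran_s+2g\int(\cosh(sf)-1)\Re\lan b^*\Pi\ran_s .
\]
The right side is at most $Cs^2\lan g^2N_b(S)+|S|\ran_s$. By Lemma \ref{apriori}, $\lan H-E_0\ran_s\leq Cs^2|S|$ for small $s$. Proposition \ref{local}, applied with $\eps/4$, then gives $s_\eps>0$ such that, for $s\leq s_\eps$,
\[
-\frac{\dd}{\dd s}\log\E\,e^{-2sN_b(f)}=2\lan N_b(f)\ran_s\geq2(1-\eps/2)\rho|S| .
\]
We integrate up to $s_\eps$ and apply Markov's inequality.
\end{proof}

We also need information on scales smaller than $\ell$, but only on average.

\begin{lemma}[Homogeneity]\label{homog}
\mbox{}\\
Fix $0\leq\phi\in C_c^\infty(\R^3)$ with $\int\phi=1$, and let $\phi_x(y)=g^3\phi(g(y-x))$. In every ground state,
\[
\int_\Lambda\E\big(\rho-N_b(\phi_x)\big)_+\dd x=o(1)\rho L^3 .
\]
\end{lemma}

\begin{proof}
Fix $\eps>0$ and take $K$ from Proposition \ref{tail}. In this proof constants may depend on $K$ and $\phi$. Let $Q_x$ be the cube of side $\ell$ centred at $x$, with its cutoff translated accordingly, and put $\tilde f_x=f_{Q_x}/\int f_{Q_x}$. With probability $1-o(1)$ we have $N_b(\tilde f_x)\geq(1-\eps)\rho$. It therefore suffices to show that $Y_x=N_b(h_x)$, where $h_x=\phi_x-\tilde f_x$, satisfies $\int\E|Y_x|\dd x=o(1)\rho L^3$.

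The function $h_x$ has integral zero, is supported in a ball of radius $C/g$, and obeys $|h_x|\leq Cg^3$ and $|\nabla h_x|\leq Cg^4$. Hence $h_x=\operatorname{div}F(\cdot-x)$ for a field $F$ supported in such a ball, with $|F|\leq Cg^2$.

Let $\varsigma(t)=t/\sqrt{1+t^2}$, so that $|t|\leq1+t\varsigma(t)$. In $\E[Y_x\varsigma(Y_x)]$ we integrate by parts in the position of each molecule. The derivative falls on $\varsigma(Y_x)$ or on $\|\Psi(X)\|^2$. By Lemma \ref{ruelle},
\[
\E|Y_x|\leq1+C\bar\rho g^4\|F\|_1+2\big(\bar\rho\|F\|_1\big)^{1/2}\Big(\int|F(y-x)|\,\|\nabla b(y)\Psi\|^2\dd y\Big)^{1/2}.
\]
Since $\|F\|_1\leq C/g$, the average over $x$ is at most $C+Cg^{-2}(\lan\TT\ran/L^3)^{1/2}$. This is $o(1)\rho$ by \eqref{means}.
\end{proof}

\section{Long-Range Order}\label{sec:order}

We begin with the positivity of \cite{Li}. Let $\mathcal F$ be the fermionic Fock space over $L^2(\Lambda)$, with annihilation operators $\mathsf c(u)$ and number operator $\mathsf N$. The space of the atoms is $\mathcal F\otimes\mathcal F$, with $\psi_\up=\mathsf c\otimes1$ and $\psi_\dn=(-1)^{\mathsf N}\otimes\mathsf c$. After conjugating the first factor by $(-1)^{\mathsf N(\mathsf N-1)/2}$, we have
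\[
\Pi(x)=\mathsf c(w_x)\otimes\mathsf c(w_x).
\]
We identify $\mathcal F\otimes\mathcal F$ with the Hilbert-Schmidt operators on $\mathcal F$, using complex conjugation in position space. If $G$ is real, $G\otimes G$ acts as $W\mapsto GWG^*$. We call $\Psi$ \emph{positive} if $\Psi(X)$ is a positive semidefinite operator for almost every $X$.

Expand $e^{-tH}$ in its Dyson series in $g$, which converges in norm at each fixed total number. For the molecules we use the Feynman-Kac formula with $h=-\frac12\nabla^2+g^2\kappa$. The result is an integral over \emph{histories}. A history is a finite family of Brownian paths. Each path starts at the initial time or at a birth vertex, and it ends at the final time or at a death vertex. The scalar weight is the Wiener measure, with Lebesgue measure for starting points and vertex times, multiplied by $g$ for each vertex and by $e^{-g^2\kappa t}$ for each path of duration $t$.

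A history acts on the atoms as $G\otimes G$. Here $G$ is the time-ordered product of the free semigroups $e^{-t\,\dd\Gamma(\xi)}$, of $\mathsf c(w_x)$ at the births and of $\mathsf c^*(w_x)$ at the deaths. Thus $G$ is real and \emph{depends only on the vertices}. It follows that $e^{-tH}$ preserves positivity, and so does $P_0=\lim_{t\to\infty}e^{-t(H-E_0)}$.

Until the proof of Theorem \ref{main}, $\Psi$ is a normalized positive ground state. We set
\[
T=\tau/g^2,\qquad\sigma^2=T/2,
\]
where $\tau\in(0,1)$ is small and independent of $g$. For a history on $[-T,T]$, let $X_t$ be the set of positions at time $t$. We multiply its scalar weight by
\begin{equation}\label{weight}
e^{2TE_0}\tr\big[\Psi(X_T)\,G\,\Psi(X_{-T})\,G^*\big]\geq0 .
\end{equation}
The total mass is $\lan\Psi,e^{-2T(H-E_0)}\Psi\ran=1$, so this defines a probability measure $\PP$. It is invariant under time reversal, and $X_0$ has the law $\|\Psi(X)\|^2\dd X$.

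We call a molecule \emph{lasting} if it lives throughout $[-T,T]$. Its \emph{centre} $m_j\in\Lambda$ is the midpoint of the two endpoints of its path, lifted to $\R^3$. The factor \eqref{weight} does not depend on the interior of the paths. Hence, given the family $m=(m_j)$, the positions of the lasting molecules at time $0$ are independent, with densities
\[
p_j(x)=\gamma_\sigma(x-m_j).
\]
Here $\gamma_\sigma$ is the periodized Gaussian with variance $\sigma^2$ in each coordinate. Let $P_m(Y)$ be the density, with respect to $\dd Y$, of the unordered set of these positions. Let $P_{-j}$ be the corresponding density with $m_j$ omitted. Then
\begin{equation}\label{palm}
P_m(Y\cup x)=\sum_jp_j(x)P_{-j}(Y).
\end{equation}

\begin{proposition}[Reduction to Gaussian points]\label{reduction}
\mbox{}\\
For $P\geq0$ let $\mathcal A(P)=\int\dd Y\big(\int_\Lambda\sqrt{P(Y\cup x)}\,\dd x\big)^2$. Then
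\[
L^3\lan\Psi,b_0^*b_0\Psi\ran\geq\E\,\mathcal A(P_m).
\]
\end{proposition}

\begin{proof}
Let $\mathscr D$ consist of the paths of all molecules which are not lasting, together with the unordered sets $A_\pm$ of positions of the lasting ones at times $\pm T$. These data determine \eqref{weight}. The sum over the ways of joining $A_\pm$ to a set $Y$ of the same cardinality at time $0$ is the permanent
\[
\Phi_\pm(Y)=\operatorname{per}\big[e^{-Th}(a,y)\big]_{a\in A_\pm,\,y\in Y}.
\]
The joint law of $\mathscr D$ and of the lasting positions thus has the form $\mathsf w(\dd\mathscr D)\,\Phi_+(Y)\Phi_-(Y)\dd Y$, with a non-negative measure $\mathsf w$.

The left side of the claim equals
\[
\iint\dd x\,\dd y\int\dd X\,\tr\big[\Psi(X\cup x)\Psi(X\cup y)\big].
\]
We expand each factor by means of $\Psi=e^{-T(H-E_0)}\Psi$, the first over the times $[0,T]$ and the second over $[-T,0]$. Every term is non-negative, being the trace of a product of two positive operators. We keep only the terms in which the path starting at $x$ reaches time $T$ and the path ending at $y$ comes from time $-T$. Let $Y\subset X$ be the set of points connected to both times $\pm T$. We include the outer endpoints of the paths through $x$ and $y$ in $A_+$ and $A_-$ respectively. All remaining factors then give the same measure $\mathsf w$ as above, and the retained terms add up to
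\[
\int\mathsf w(\dd\mathscr D)\int\dd Y\int\Phi_+(Y\cup x)\dd x\int\Phi_-(Y\cup y)\dd y\ \geq\ \int\mathsf w(\dd\mathscr D)\,\mathcal A(\Phi_+\Phi_-).
\]
The last step is the Cauchy-Schwarz inequality.

For fixed $\mathscr D$, the function $\Phi_+\Phi_-$ is a sum of non-negative multiples of densities $P_m$. The sum runs over the matchings of $A_-$ with $A_+$ and over the windings of the paths. The coefficients, together with $\mathsf w$, give the law of $m$. Finally, $\mathcal A$ is homogeneous of degree one and superadditive, because $(a,b)\mapsto\sqrt{ab}$ is. The claim follows.
\end{proof}

We next show that centres are abundant. From now on $K$ is the constant of Proposition \ref{tail} for $\eps=1/4$. Let $n_Q$ be the number of centres in the cube $Q$. We call $Q$ \emph{good} if $n_Q\geq\rho\ell^3/2$, and \emph{bad} otherwise.

\begin{lemma}[Bad cubes are rare]\label{peierls}
\mbox{}\\
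Let $\tau$ be small enough. For small $g$, any $k$ given cubes are all bad with probability at most $p^k$, where $p=e^{-cg^{-5}}$. Moreover, $\E\,n_Q^2\leq C(\rho\ell^3)^2$, and the expected number of molecules at time $0$ which are not lasting is at most $C\tau\rho L^3$.
\end{lemma}

\begin{proof}
Among the molecules lying in a set $S$ at time $0$, let $D_1$ count those which die before $T$, and $D_2$ those born after $-T$. Let $D_3$ count the lasting ones at distance at least $1/g$ from their centre. We claim that
\begin{equation}\label{poisson}
\E(1+s)^{D_i}\leq e^{Cs\tau\rho|S|},\qquad s\geq0,\quad i=1,2,3 .
\end{equation}

To compute the $k$-th factorial moment of $D_1$, we single out $k$ molecules, ordered by their times of death, and sum over all the others. With $\bar H=H-E_0$, the result is
\[
k!\,g^k\int_{S^k}\dd x\int_{0<t_1<\dots<t_k<T}\dd t\,\big\lan\Psi,\Pi^*_ke^{-(t_k-t_{k-1})\bar H}\cdots\Pi_1^*e^{-t_1\bar H}b(x_1)\cdots b(x_k)\Psi\big\ran .
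\]
Here $\Pi_j^*=\int e^{-t_jh}(x_j,y)\Pi^*(y)\dd y$ has norm at most $\|w\|_2^2$. By Lemma \ref{ruelle}, the moment is at most $(gT\|w\|_2^2\bar\rho^{1/2}|S|)^k\leq(C\tau\rho|S|)^k$. This proves \eqref{poisson} for $D_1$. Time reversal gives it for $D_2$.

For $\varphi\geq0$, conditioning on the centres and using Lemma \ref{ruelle} gives
\begin{equation}\label{centres}
\E\prod_j\big(1+(\gamma_\sigma*\varphi)(m_j)\big)\leq\E\prod_{x\in X_0}(1+\varphi(x))\leq e^{\bar\rho\int\varphi}.
\end{equation}
On $\R^3$ the Gaussians satisfy $1_{|x|\geq1/g}\,\gamma_\sigma\leq g^2x^2\gamma_\sigma\leq C\tau\gamma_{2\sigma}$. Given $m$, the molecule $j$ is therefore counted in $D_3$ with probability at most $C\tau(\gamma_{2\sigma}*1_S)(m_j)$, independently of the others. Since $\gamma_{2\sigma}=\gamma_\sigma*\gamma_{\sqrt3\sigma}$, the bound \eqref{poisson} for $D_3$ follows from \eqref{centres}.

Now let $S$ be the union of the $k$ cubes. The support of $\theta_Q$ is at distance at least $1/g$ from $\partial Q$, so
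\[
\sum_{Q\subset S}n_Q\geq N_b(f_S)-D_1-D_2-D_3,
\]
where $N_b(f_S)$ is evaluated at time $0$. If all the cubes are bad, then either $N_b(f_S)\leq\frac34\rho|S|$ or some $D_i\geq\rho|S|/12$. By Proposition \ref{tail} and \eqref{poisson} with $s=1$, this has probability at most $4e^{-c\rho|S|}$ when $\tau$ is small. As $\rho|S|\geq ckg^{-5}$, the first assertion follows.

For the second, use $1_Q\leq C\gamma_\sigma*1_Q$ and \eqref{centres} with $\varphi=1_Q/(\bar\rho\ell^3)$. The third follows from \eqref{poisson} with $S=\Lambda$ and $s\to0$.
\end{proof}

Label the cubes by $\Z_M^3$, and let $O$ be the cube at the origin. A \emph{layer} is a set of cubes with one coordinate fixed. Let $\Omega$ be the event that $O$ is good and every layer contains a good cube. Then $\PP(\Omega^c)\leq p+3Mp^{M^2}=o(1)$. On $\Omega$ we define the probability density
\[
\bar P=\frac1{n_O}\sum_{m_i\in O}P_{-i}.
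\]
The next proposition says that removing a point near the origin has almost the same effect as removing one anywhere else, however far away.

\begin{proposition}[Hiding a missing point]\label{hide}
\mbox{}\\
Fix $\tau$ as in Lemma \ref{peierls}. For each cube $Q\neq O$ there is a random variable $J_Q\geq1$, defined on $\Omega$, such that
\[
\int\sqrt{\bar P\,P_{-j}}\,\dd Y\geq J_Q^{-1/2}\quad\text{whenever }m_j\in Q,\qquad\E\big[1_\Omega(J_Q-1)\big]\leq\eta',
\]
where $\eta'=o(1)$ does not depend on $Q$.
\end{proposition}

\begin{proof}
After permuting and reflecting the axes, $Q=(n,y)$ with $y\in\Z^2$, $|y|\leq n$ and $1\leq n\leq M/2$. Let $(v_s)$ be the path of Lemma \ref{paths}, chosen independently of the history. For $0\leq s<n$, let $Q_s$ be a good cube nearest to $(s,v_s)$ within the layer $\{s\}\times\Z_M^2$, and let $r_s$ be its distance from $(s,v_s)$. Thus $Q_0=O$. We put $r_n=0$.

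Fix the centres and an index $j$ with $m_j\in Q$. Independently for each $s<n$, choose $k_s$ uniformly among the indices of the centres in $Q_s$, and set $k_n=j$. These indices are distinct, since the centres lie in different layers. Let $\delta_s$ be a shortest vector from $m_{k_s}$ to $m_{k_{s+1}}$ on the torus. Then
\[
|\delta_s|\leq C\ell(1+r_s+r_{s+1}).
\]

Lift the centres to $\R^3$. Let $\mathsf Q$ be the law of independent \emph{labelled} Gaussian points, with means $m_i$ for $i\neq j$ and variance $\sigma^2$. Let $\mathsf Q_k$ be the law obtained by adding $\delta_s$ to the mean with label $k_s$, for every $s<n$. When we project to the torus and forget the labels, $\mathsf Q$ becomes $P_{-j}$ and $\mathsf Q_k$ becomes $P_{-k_0}$. The average of $\mathsf Q_k$ over $v$ and $k$ therefore becomes $\bar P$.

Let $\mathcal L$ be the density of this average with respect to $\mathsf Q$. Forgetting information can only increase the overlap of the square roots of two measures. Together with H\"older's inequality and $\int\mathcal L\,\dd\mathsf Q=1$, this gives
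\begin{equation}\label{holder}
\int\sqrt{\bar PP_{-j}}\,\dd Y\geq\int\mathcal L^{1/2}\dd\mathsf Q\geq\Big(\int\mathcal L^2\dd\mathsf Q\Big)^{-1/2}.
\end{equation}
Denote an independent copy of $(v,k)$ by primes. A Gaussian integration yields
\[
\int\mathcal L^2\dd\mathsf Q=\E_{v,k,v',k'}\exp\Big(\sigma^{-2}\sum_{s<n}1_{k_s=k_s'}\,\delta_s\cdot\delta_s'\Big).
\]
We have $|\delta_s||\delta'_s|/\sigma^2\leq BR_s$, where
\[
B=CK^2/\tau,\qquad R_s=1+r_s^2+r_{s+1}^2+r_s'^2+r_{s+1}'^2 .
\]
Given $v$ and $v'$, the events $k_s=k'_s$ are independent, and each has probability at most $2/(\rho\ell^3)$. Such an event is possible only if $Q_s=Q_s'$, in which case $|v_s-v_s'|\leq r_s+r_s'\leq R_s$. Consequently
\[
\int\mathcal L^2\dd\mathsf Q\leq J_Q:=\E_{v,v'}\prod_{s<n}\Big(1+\frac2{\rho\ell^3}\,e^{-|v_s-v_s'|}e^{(B+1)R_s}\Big).
\]
The right side does not depend on $j$. By \eqref{holder}, the first assertion is proved.

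We now fix $v,v'$ and average over the history. On $\Omega$ we have $r_s\leq M/2$. If $r_s=r$, then $r^2$ specified cubes of the layer $s$ are bad. Different layers are disjoint, so for any set $I'$ of layers Lemma \ref{peierls} gives
\[
\E\Big[1_\Omega\exp\Big(4(B+1)\sum_{s\in I'}r_s^2\Big)\Big]\leq\Big(\sum_{r\geq0}e^{4(B+1)r^2}p^{r^2}\Big)^{|I'|}\leq2^{|I'|}
\]
for small $g$. The same holds for $r_s'$. For $I\subset\{0,\dots,n-1\}$ and $I'=I\cup(I+1)$, we have $\sum_IR_s\leq|I|+2\sum_{I'}(r_s^2+r_s'^2)$. By the Cauchy-Schwarz inequality,
\[
\E\Big[1_\Omega\prod_{s\in I}e^{(B+1)R_s}\Big]\leq\big(4e^{B+1}\big)^{|I|}.
\]
Expanding the product in $J_Q$ and applying Lemma \ref{paths}, we conclude that
\[
\E\big[1_\Omega(J_Q-1)\big]\leq\E_{v,v'}\prod_{s<n}\big(1+\eta e^{-|v_s-v_s'|}\big)-1\leq C\eta,\qquad\eta=\frac{8e^{B+1}}{\rho\ell^3}.
\]
Since $B$ does not depend on $g$ and $\rho\ell^3\geq cg^{-5}$, we may take $\eta'=C\eta$.
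\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part (i).} The first relation is \eqref{means}. For the second, we first assume that $\Psi$ is positive, and we fix a small $\tau$.

Call a cube $Q$ \emph{linked} if $\Omega$ holds, $Q\neq O$ and $J_Q\leq1+\sqrt{\eta'}$. By Proposition \ref{hide}, each $Q\neq O$ is linked with probability $1-o(1)$. Let $\nu=\sum_jp_j$, and let $\nu'$ be the same sum restricted to the centres in linked cubes. We use the Cauchy-Schwarz inequality in $Y$, then \eqref{palm} and the concavity of the square root. On $\Omega$ this gives
\begin{align*}
\mathcal A(P_m)^{1/2}&\geq\int\dd x\int\dd Y\sqrt{\bar P(Y)P_m(Y\cup x)}\\
&\geq\int\dd x\,\nu'(x)^{-1/2}\sum_{j\ \rm linked}p_j(x)\int\sqrt{\bar PP_{-j}}\,\dd Y\ \geq\ (1-o(1))\int\sqrt{\nu'} ,
\end{align*}
where the middle expression is zero if there are no linked centres. Outside $\Omega$ we have $\nu'=0$, so the final bound holds there too. Furthermore,
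\begin{equation}\label{sqrt}
\sqrt{\rho\nu'}\geq\min(\rho,\nu')\geq\rho-(\rho-\nu)_+-(\nu-\nu').
\end{equation}

By Lemma \ref{peierls}, the Cauchy-Schwarz inequality and $M\to\infty$,
\[
\E\int(\nu-\nu')=\sum_Q\E\big[n_Q1_{Q\text{ not linked}}\big]=o(1)\rho L^3 .
\]
To estimate $(\rho-\nu)_+$, take $\phi$ in Lemma \ref{homog} with support in the ball of radius $\tau$, and set $\tilde\nu(x)=\int\phi_x\nu$. The kernel $\phi_x$ has radius $\tau/g=\sqrt{2\tau}\,\sigma$. Hence $\|\nu-\tilde\nu\|_1$ is at most $C\sqrt\tau$ times the number of centres. Moreover, $\tilde\nu(x)$ is the conditional expectation, given $m$, of the contribution of the lasting molecules to $N_b(\phi_x)$. Jensen's inequality and Lemmas \ref{homog} and \ref{peierls} give
\[
\E\int(\rho-\nu)_+\leq C\sqrt\tau\rho L^3+\int\E\big(\rho-N_b(\phi_x)\big)_+\dd x+C\tau\rho L^3\leq(C\sqrt\tau+o(1))\rho L^3 .
\]
We insert these bounds in \eqref{sqrt} and apply Proposition \ref{reduction}:
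\[
\lan b_0^*b_0\ran\geq L^{-3}\big(\E\,\mathcal A(P_m)^{1/2}\big)^2\geq(1-C\sqrt\tau-o(1))\rho L^3 .
\]
Since $\tau$ is arbitrarily small, \eqref{means} shows that $N_+=N_b-b_0^*b_0$ satisfies
\begin{equation}\label{depletion}
\lan\Psi,N_+\Psi\ran=o(1)\rho L^3 .
\end{equation}

An arbitrary normalized ground state can be written as $\Psi=\Psi_1-\Psi_2+i(\Psi_3-\Psi_4)$, with positive vectors $\Psi_l$ of norm at most one. Applying $P_0$, we may assume that the $\Psi_l$ are positive ground states or zero. The triangle inequality for $\|N_+^{1/2}\cdot\|$ extends \eqref{depletion} to $\Psi$.

\medskip

\emph{Part (ii).} We resolve the identity by the coherent states $|z\ran$ of the mode $b_0$, and put $\zeta=gzL^{-3/2}$. For observables of the atoms this gives a decomposition $\omega_0=\int\mathsf m(\dd\zeta)\,\omega_\zeta$. The probability measure $\mathsf m$ is rotation invariant, because $\omega_0$ is invariant under the group generated by $N_a+2N_b$. Almost every $\omega_\zeta$ is translation invariant, because $b_0$ commutes with translations. By part (i), $\int|\zeta|^2\mathsf m(\dd\zeta)\leq C$.

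The modes $q\neq0$ have non-negative free energy. By \eqref{depletion}, their coupling to the atoms is bounded by $Cg\,\omega_0(N_+)^{1/2}L^{3/2}=o(1)L^3$. Proposition \ref{energy} therefore implies
\begin{equation}\label{final}
\int\mathsf m(\dd\zeta)\big[\kappa|\zeta|^2+L^{-3}\omega_\zeta(H_\zeta)\big]\leq e(\kappa)+o(1).
\end{equation}
By \eqref{bog}, the integrand is at least $\mathcal E(|\zeta|)-C(1+|\zeta|)/L$. Indeed, the gradient of $\xi-E_s$ is bounded by $C(1+s)(1+|k|)^{-4}$, which controls the Riemann sum. Thus \eqref{convex} gives $\int(|\zeta|-\Delta)^2\mathsf m(\dd\zeta)=o(1)$.

Let $\zeta'=\Delta\zeta/|\zeta|$. Since $\|H_\zeta-H_{\zeta'}\|\leq CL^3|\zeta-\zeta'|$, we may replace $\zeta$ by $\zeta'$ in the Hamiltonian and in the first term of \eqref{final}. Let $\alpha_{k\sigma}$ be the quasi-particle operators of $H_{\zeta'}$. From \eqref{bog} and $E_\Delta\geq c$ we obtain
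\[
\int\mathsf m(\dd\zeta)\,d_\zeta=o(1),\qquad d_\zeta:=L^{-3}\sum_{k,\sigma}\omega_\zeta(\alpha^*_{k\sigma}\alpha_{k\sigma}).
\]

Each factor of $A$ is the sum of a quasi-particle annihilation operator and a quasi-particle creation operator. Both have norm at most $\|u_j\|_2$, and their Fourier coefficients are bounded by $L^{-3/2}\|u_j\|_1$. By translation invariance, each annihilation operator $\alpha$ arising in this way satisfies $\omega_\zeta(\alpha^*\alpha)\leq\|u_j\|_1^2d_\zeta$.

We bring $A$ to normal order. The scalar term is $\omega_{\zeta'}^{\rm BCS}(A)$. Every other term ends with an annihilation operator or begins with a creation operator. Its expectation in $\omega_\zeta$ is thus at most $Cd_\zeta^{1/2}$, where $C$ depends on the $u_j$ but not on the $x_j$. Integration over $\zeta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{odlro}]
For $|\zeta|=\Delta$, the BCS state satisfies
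\[
\omega^{\rm BCS}_\zeta(\Pi(x))=\frac\zeta{L^3}\sum_k\frac{\hat w^4}{2E_\Delta}=(\kappa+o(1))\zeta .
\]
By Wick's theorem, $\omega_\zeta^{\rm BCS}(\Pi^*(x)\Pi(y))$ is the squared modulus of this number plus the square of the real number $\omega_\zeta^{\rm BCS}(\psi_\up^*(w_x)\psi_\up(w_y))$. The first bound now follows from Theorem \ref{main}(ii). For the second, translation invariance gives $\Re\omega_0(b^*(x)b(y))\geq L^{-3}\omega_0(b_0^*b_0-N_+)$, and we apply Theorem \ref{main}(i).
\end{proof}

\end{document}
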